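\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, times}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}
\newcommand{\myparagraph}[1]{\par\medskip\noindent\textbf{\boldmath #1}}

\begin{document}

\begin{flushleft}
{\huge\bf Deterministic Distributed Edge-Coloring\\ in Log-Star Time\par}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.8cm}

\begin{abstract}
We give a deterministic distributed algorithm that computes a $(2+\eps)\Delta$-edge-coloring in $O(\log^* n)$ rounds, for every constant $\eps>0$ and every maximum degree $\Delta$, with messages of $O(\log n)$ bits. This matches Linial's lower bound. Previous deterministic algorithms with this runtime need $\Theta(\Delta^2)$ colors. For exactly $2\Delta-1$ colors, our method takes $O(\log\Delta\cdot\log^*\Delta+\log^* n)$ rounds of the \LOCAL{} model, improving on the $O(\log^{12}\Delta+\log^* n)$ bound of Balliu, Brandt, Kuhn, and Olivetti [PODC'22]. It also leads to a $(1+\eps)\Delta$-edge-coloring in $O(\log n)$ rounds whenever $\Delta$ exceeds a constant depending on $\eps$, which is optimal as a function of $n$. The main ingredients are a local lemma algorithm whose runtime is essentially independent of the degree, and a way of letting nodes veto color samples so that no edge is left uncolored.
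\end{abstract}

\section{Introduction \& Related Work}

A greedy procedure colors the edges of any graph of maximum degree $\Delta$ with $2\Delta-1$ colors. How quickly a network can find a coloring of about this size is one of the oldest questions on distributed graph algorithms. The only known lower bound is Linial's $\Omega(\log^* n)$~\cite{Lin92}, which does not involve $\Delta$. Yet all known deterministic algorithms with $O(\Delta)$ colors become much slower as $\Delta$ grows. We show that for $(2+\eps)\Delta$ colors, Linial's bound can be attained regardless of the degree.

\subsection{Background}

\myparagraph{\LOCAL{} and \CONGEST{} Models.}
The network is a simple graph $G$ with $n$ nodes, which have distinct $O(\log n)$-bit identifiers and know $n$ and an upper bound $\Delta\le n$ on the degrees. In each synchronous round, a node performs an arbitrary local computation and exchanges one message with each neighbor. Messages are unbounded in the \LOCAL{} model and have $O(\log n)$ bits in the \CONGEST{} model. In the end, both endpoints of each edge must know its color. We write $[k]=\{1,\dots,k\}$, take logarithms to base $2$, and adopt the convention that $\log^* x\ge1$.

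\myparagraph{History, Edge-Coloring in Polylogarithmic Time:}
Fischer, Ghaffari, and Kuhn~\cite{FGK17} gave the first deterministic $(2\Delta-1)$-edge-coloring algorithm with polylogarithmic runtime. The best bounds in terms of $n$ are now $O(\log^2\Delta\log n)$~\cite{GK21} and $\tilde O(\log^{5/3}n)$~\cite{GG24}.\footnote{The notation $\tilde O(f)$ hides factors that are polylogarithmic in $f$.}

Ghaffari, Kuhn, Maus, and Uitto~\cite{GKMU18} then went below the greedy threshold. They computed a $(1+\eps)\Delta$-edge-coloring in polylogarithmic time for $\Delta=\Omega(\eps^{-1}\log\eps^{-1}\log n)$. For constant $\eps$, the current bound is $\tilde O(\log^2 n)$ rounds with $(1+\eps)\Delta+O(\sqrt{\log n})$ colors~\cite{BMV26}. Without the additive term it is $\tilde O(\log^3 n)$ rounds, for $\Delta$ above a constant; see~\cite{CD26}. Chang et al.~\cite{CHLPU18} showed that any palette of at most $2\Delta-2$ colors requires $\Omega(\log_\Delta n)$ rounds deterministically.

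\myparagraph{The Dependence on $\Delta$:}
Linial's algorithm~\cite{Lin92} finds an $O(\Delta^2)$-edge-coloring in $O(\log^* n)$ rounds. To our knowledge, no asymptotically smaller palette has been published for deterministic algorithms with this runtime. Barenboim and Elkin~\cite{BE11} obtain $O(\Delta^{1+\eps})$ colors in $O(\log\Delta+\log^* n)$ rounds.

For $2\Delta-1$ colors, a sequence of improvements~\cite{PR01,FHK16,Kuh20,BKO20} led from $O(\Delta+\log^* n)$ rounds to the $O(\log^{12}\Delta+\log^* n)$ rounds of Balliu, Brandt, Kuhn, and Olivetti~\cite{BBKO22}. The same work computes an $(8+\eps)\Delta$-edge-coloring in $\log^{O(1)}\Delta+O(\log^* n)$ rounds of \CONGEST. Like~\cite{GKMU18}, it handles large degrees by halving them repeatedly, and such a recursion has $\Omega(\log\Delta)$ levels. This leaves the following question.
\begin{center}
\emph{Does the time needed for an $O(\Delta)$-edge-coloring have to grow with $\Delta$ at all?}
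\end{center}

\subsection{Our Contributions}

Our main result answers this question in the negative, even arbitrarily close to the greedy threshold.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, there is a deterministic \CONGEST{} algorithm that edge-colors any $n$-node graph of maximum degree at most $\Delta$ with at most $(2+\eps)\Delta$ colors in $O(\log^* n)$ rounds. The hidden constant depends only on $\eps$.
\end{theorem}

At the threshold itself, the dependence on $\Delta$ becomes nearly logarithmic. This also holds for list coloring, with no restriction on the color space. Let $\deg(e)$ be the number of edges adjacent to $e$.

\begin{theorem}\label{thm:list}
Let $s\in[\Delta]$, and suppose that every edge $e$ has a list of at least $\deg(e)+s$ colors, known to its endpoints. There is a deterministic \LOCAL{} algorithm that properly colors the edges from their lists in
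\[
O\big(\log(2\Delta/s)\cdot\log^*\Delta+\log^* n\big)
\]
rounds. In particular, a $(2\Delta-1)$-edge-coloring can be computed in $O(\log\Delta\cdot\log^*\Delta+\log^* n)$ rounds.
\end{theorem}

Theorem~\ref{thm:main} also lets us dispense with the recursive degree splitting in the regime of~\cite{GKMU18}.

\begin{theorem}\label{thm:few}
For every constant $\eps>0$, there are a constant $\Delta_0$ and a deterministic \LOCAL{} algorithm that, for all $\Delta\ge\Delta_0$, computes an edge-coloring with at most $(1+\eps)\Delta$ colors in $O(\log n)$ rounds.
\end{theorem}

Together with the lower bounds of~\cite{Lin92,CHLPU18}, these theorems determine the worst-case deterministic complexity of $c\Delta$-edge-coloring as a function of $n$, for every constant $c>1$ other than $2$. On graphs with $\Delta\ge\Delta_0(c)$, it is $\Theta(\log^* n)$ if $c>2$ and $\Theta(\log n)$ if $c<2$. They also improve the randomized complexity of $(2\Delta-1)$-edge-coloring, which was $\tilde O(\log^{5/3}\log n)$~\cite{GG24}.

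\begin{corollary}\label{cor:greedy}
In the \LOCAL{} model, a $(2\Delta-1)$-edge-coloring can be computed deterministically in $O(\log n)$ rounds, and with high probability in $O(\log\log n\cdot\log^* n)$ rounds.
\end{corollary}

The proofs of Theorems~\ref{thm:main} and~\ref{thm:list} use only Hall's theorem and elementary probability. Theorem~\ref{thm:few} also uses the results stated at the start of Section~\ref{sec:few}, among them a recent algorithm for bipartite graphs of constant degree~\cite{BBN26}. Our algorithms do use the unbounded local computation that the models allow: the nodes find a fixed lookup table by exhaustive search. We do not settle whether $O(\log^* n)$ rounds suffice for exactly $2\Delta-1$ colors.

\subsection{Our Method in a Nutshell}

A one-round algorithm shows why $\Delta^2$ colors are not a barrier. Suppose that the edges are properly labeled with $m$ labels. Fix a set of $D$ colors for each label, such that any $j\le\Delta$ of the sets cover at least $2jD/3$ colors. Random sets of size $D=\Theta(\log m)$ from a palette of size $\Theta(\Delta\log m)$ have this property. By Hall's theorem, each node can give every incident edge two thirds of its set, with no color given to two edges. The shares that an edge receives from its two endpoints intersect, and any color in the intersection is safe.

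To approach $2\Delta$ colors, we need a version of this step that loses only a constant factor and works with arbitrary lists. It has two components.

The first is an algorithm for the following problem. Every edge carries a random variable, and every node has a bad event of probability at most $K^{-\Delta}$ that depends on its incident variables. Replace each variable by a $D\times D$ matrix of independent copies, in which one endpoint will choose the row and the other the column. A node is in trouble only if each of its $D$ choices can be completed badly by its neighbors. For $D=K/2$, this has probability at most $(2^{K/2})^{-\Delta}$. So one round of communication raises $K$ to $2^{K/2}$. Starting from $K=8$, after $O(\log^* n)$ rounds the probability is so small that one fixed table of values works for all possible inputs.

The second component deals with the fact that an edge losing all its sampled colors is much more likely than $8^{-\Delta}$. We give each edge a sequence of color samples, the $i$-th of size $\Theta(1+\log i)$. Except with probability $8^{-\Delta}$, a node can \emph{veto} $O(\Delta)$ samples so that the remaining ones overlap little. Each edge then takes an early sample that neither endpoint has vetoed. This sample may be large, but only if some endpoint has spent many vetoes on the edge. That endpoint can afford to reserve almost the whole sample for the edge, because its vetoes total $O(\Delta)$. The other endpoint makes the final choice, for which it needs just one color per edge.

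\subsection{Other Related Work}

\myparagraph{Local Lemmas with an Exponential Criterion:}
Brandt, Maus, and Uitto~\cite{BMU19} solve the problem of our first component in $O(\Delta+\log^* n)$ rounds when the probabilities are below $2^{-\Delta}$. At $2^{-\Delta}$ it includes sinkless orientation and needs $\Omega(\log_\Delta n)$ rounds deterministically~\cite{BFH16,CKP19}. We ask for $8^{-\Delta}$ and remove the linear term. Our recursion is close in spirit to the $\log^*$-round two-party random selection protocol of Sanghvi and Vadhan~\cite{SV05} and to Linial's iterated color reduction. Letting each endpoint choose one coordinate appears in Kuhn's defective edge-coloring~\cite{Kuh09}.

\myparagraph{Origins of the Other Ingredients:}
Intersecting majorities of expanding sets were used by Upfal and Wigderson~\cite{UW87} to simulate shared memory. Our rule for protecting edges resembles the treatment of blocked switches in nonblocking networks~\cite{ALM96}. Sublists that are precomputed for all possible local inputs appear in~\cite{FHK16,MT20}, and we bound families of disjoint bad sets in the manner of Erd\H{o}s and Tetali~\cite{ET90}. The reduction from short lists to long lists follows~\cite{FHK16,Kuh20,BKO20}. Coloring a graph through random-like bipartite subgraphs goes back to Karloff and Shmoys~\cite{KS87}.

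\myparagraph{Other Palettes below $2\Delta-1$:}
Bernshteyn~\cite{Ber22} computes a $(\Delta+1)$-edge-coloring in time polynomial in $\Delta$ and $\log n$. One can obtain $3\Delta/2$ colors in $O(\Delta^2\log n)$ rounds~\cite{BMNSU25}, and $(3/2+\eps)\Delta$ colors in $O(\log^2\Delta\log n)$ rounds for constant $\eps$~\cite{MNS26}.

\section{Distributed Edge-Coloring through Long Lists}\label{sec:main}

\myparagraph{Algorithm Outline.}
The core of our algorithms colors a graph whose lists are longer than its maximum degree by a large constant factor. We first use it to compute an $O(\Delta)$-edge-coloring. Merging color classes cuts the graph into a constant number of \emph{batches}, each of much smaller degree. We then use the core again to color the batches one after another.

The core is the following lemma, which is proved in Section~\ref{sec:proof}. Its forbidden sets let a node exclude colors without sending them to its neighbors, and they are needed only for \CONGEST. Colors are integers, all nodes know the numerical parameters, and neighbors have already exchanged their identifiers.

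\begin{lemma}[\textbf{The Long List Lemma}]\label{lem:long}
Let $a\ge7$ and $d\ge1$ be integers, and let $C_a:=3500a^3$. Let $H$ be a graph of maximum degree at most $d$, given with a proper edge-coloring with $m$ colors. Suppose that every edge $e=\{u,v\}$ has a list $L_e$ of exactly $\ell\ge C_a d$ colors, known to both endpoints. Suppose further that $u$ and $v$ privately hold sets $F_{u,e},F_{v,e}\subseteq L_e$ of forbidden colors, with
\[
|F_{u,e}|+|F_{v,e}|\le(1-7/a)\,\ell .
\]
Then a deterministic algorithm properly colors all edges in $O(\log^*(m+\ell))$ rounds, giving each edge $e=\{u,v\}$ a color in $L_e\setminus(F_{u,e}\cup F_{v,e})$. Its messages have $O(a^2\log(m+\ell))$ bits.
\end{lemma}

When no colors are forbidden, we take $a=7$ and write $C:=C_7$. The pairs of endpoint identifiers form a proper edge-coloring of $G$ with $n^{O(1)}$ colors. Applying the lemma with $d=\Delta$ and all lists equal to $[C\Delta]$ therefore gives a $C\Delta$-edge-coloring in $O(\log^* n)$ rounds of \CONGEST. Both algorithms below start by computing this coloring $\psi$, and they use it as the given coloring in all later calls.

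\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\le1$. Let $q:=\lfloor(2+\eps)\Delta\rfloor$, $a:=\lceil21/\eps\rceil$, and $g:=\max\{1,\lfloor q/C_a\rfloor\}$. Note that $g\ge q/(2C_a)\ge\Delta/C_a$. Group the color classes of $\psi$ into at most $C\cdot C_a$ batches of at most $g$ classes each, and process the batches in order.

For an edge $e=\{u,v\}$ of the current batch, let $L_e:=[q]$, and let $F_{u,e}$ and $F_{v,e}$ be the colors already used at $u$ and at $v$. Their sizes add up to at most $2\Delta-2$, and
\[
q-(2\Delta-2)\ \ge\ \eps\Delta\ \ge\ \eps q/3\ \ge\ 7q/a .
\]
If $q\ge C_a$, Lemma~\ref{lem:long} with $d=g$ and $\ell=q$ extends the coloring to the batch. Otherwise the batch is a matching and $q$ is bounded by a constant. The endpoints then exchange their sets of used colors and take the smallest free one. There are $O(1)$ batches, and each takes $O(\log^*\Delta)$ rounds of \CONGEST.
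\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
A color is \emph{available} for an uncolored edge if it is in its list and is not used on an adjacent edge. Under any partial coloring, an edge with $j$ uncolored adjacent edges has at least $j+s$ available colors.

The algorithm runs in phases with a parameter $\ell$, which starts at $2^{\lceil\log\Delta\rceil}$ and is halved after each phase. We maintain that the uncolored graph has maximum degree at most $2\ell$ at the start of a phase.

A phase first computes an auxiliary $2C\ell$-edge-coloring of the uncolored graph, by Lemma~\ref{lem:long} with $d=2\ell$. Let $g:=\max\{1,\lfloor\ell/C\rfloor\}\ge\ell/(2C)$. Group the auxiliary color classes into at most $4C^2$ batches of at most $g$ classes each, and process the batches in order. In the current batch, every edge with at least $\ell$ available colors takes the smallest $\ell$ of them as its list. These edges are then colored from their lists. If $\ell\ge C$, this is done by Lemma~\ref{lem:long} with $d=g$. Otherwise they form a matching and can choose freely.

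An edge that stays uncolored had fewer than $\ell$ available colors at its turn, so it has fewer than $\ell$ uncolored adjacent edges. Hence the uncolored graph has maximum degree at most $\ell$ after the phase, as required. In the first phase with $\ell\le s$, no edge stays uncolored. There are thus $O(\log(2\Delta/s))$ phases of $O(\log^*\Delta)$ rounds each.
\end{proof}

\subsection{Proof of The Long List Lemma}\label{sec:proof}

Section~\ref{sec:lll} gives the local lemma algorithm. Section~\ref{sec:samples} uses it to fix color samples for all edges, and Section~\ref{sec:finish} turns the samples into a coloring in $O(1)$ further rounds.

\subsubsection{Avoiding Exponentially Unlikely Events}\label{sec:lll}

Every node orders its incident edges arbitrarily. The \emph{density} of a subset of a finite set is its probability under the uniform distribution.

\begin{lemma}\label{lem:lll}
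Let $H$ have maximum degree at most $d$, where $d\ge1$, and let $\varphi:E(H)\to[m]$ be a given proper edge-coloring. Let $\Omega$ be a finite nonempty set. Suppose that every node $v$ holds a set $B_v\subseteq\Omega^{\deg(v)}$ of density at most $8^{-d}$, taken from a globally known family of at most $\Phi$ such sets.

Then the endpoints of each edge $e$ can deterministically agree on a value $x_e\in\Omega$, such that $(x_e)_{e\ni v}\notin B_v$ for every node $v$. This takes $O(\log^*(m\Phi))$ rounds with messages of $O(\log\log(4m\Phi))$ bits.
\end{lemma}

\begin{proof}
Let $D^*:=1+\lceil\log(2m\Phi)\rceil$, $K_0:=8$, and $\Omega_0:=\Omega$. For $j\ge0$ define
\[
D_j:=\min\{K_j/2,\,D^*\},\qquad K_{j+1}:=2^{D_j},\qquad \Omega_{j+1}:=\Omega_j^{D_j\times D_j}.
\]
Let $t$ be the smallest positive integer with $D_{t-1}=D^*$. As long as $D_j<D^*$ we have $K_{j+1}=2^{K_j/2}$, so $t=O(\log^*(m\Phi))$. Moreover, $K_t>2m\Phi$.

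On each edge, the endpoint with the smaller identifier owns the rows and the other owns the columns. For a matrix on an edge at $v$, \emph{line $i$ of $v$} is row $i$ or column $i$, according to which of them $v$ owns. The \emph{type} of $v$ consists of $B_v$ and, for each incident edge, its color under $\varphi$ and whether $v$ owns its rows. There are at most $\Phi(2m)^d$ possible types, and in each of them the edge colors are distinct.

\myparagraph{The bad sets.}
Let $B_v^0:=B_v$. Given $B_v^j\subseteq\Omega_j^{\deg(v)}$, consider a tuple of matrices from $\Omega_{j+1}$, one for each edge at $v$. Call an index $i\in[D_j]$ \emph{unsafe} if one can select an entry from line $i$ of $v$ in each matrix so that the selected tuple lies in $B_v^j$. Let $B_v^{j+1}$ be the set of tuples for which all $D_j$ indices are unsafe. These sets depend only on the type of $v$.

We show by induction that $B_v^j$ has density at most $K_j^{-d}$. This holds for $j=0$. Draw the matrices uniformly, so that all their entries are independent and uniform in $\Omega_j$. For a fixed index there are at most $D_j^d$ ways to select the entries, so it is unsafe with probability at most $(D_j/K_j)^d\le2^{-d}$. Different indices involve disjoint sets of entries, so they are unsafe independently. Hence $B_v^{j+1}$ has density at most $2^{-dD_j}=K_{j+1}^{-d}$.

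\myparagraph{The table.}
Choose a function $\tau:[m]\to\Omega_t$ uniformly at random. For a fixed type, the tuple $(\tau(\varphi(e)))_{e\ni v}$ is uniform, because the colors are distinct. It thus lies in $B_v^t$ with probability at most $K_t^{-d}$. Since $\Phi(2m)^dK_t^{-d}<1$, some $\tau$ avoids this for all possible types at once. Every node computes the lexicographically first such $\tau$, without communication.

\myparagraph{Algorithm:}
Every edge $e$ starts with the value $\tau(\varphi(e))\in\Omega_t$. For $j=t-1,\dots,0$, the nodes do the following in one round. The current values at $v$ form a tuple outside $B_v^{j+1}$, so $v$ has an index $i_v$ that is not unsafe. It sends $i_v$ to its neighbors. Each edge $\{u,v\}$ then replaces its matrix by the entry in which line $i_u$ of $u$ meets line $i_v$ of $v$.

All new values at $v$ come from line $i_v$ of $v$, so they form a tuple outside $B_v^j$. After $t$ rounds the values lie in $\Omega$ and avoid every $B_v$. Each message has at most $\lceil\log D^*\rceil$ bits.
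\end{proof}

\subsubsection{Samples with Few Repeated Colors}\label{sec:samples}

We return to the setting of Lemma~\ref{lem:long}. Every edge $e$ gets $(6d+1)^2$ \emph{samples}, numbered from $1$. Sample $i$ has \emph{weight} $k(i):=1+\lfloor\log i\rfloor$, and it is a sequence of $a^2k(i)$ entries from $L_e$. An edge has at most $2^{j-1}$ samples of weight $j$, so
\begin{equation}\label{eq:series}
\sum_i y^{k(i)}\ \le\ \frac{y}{1-2y}\ \le\ 2y\qquad\text{for }0<y\le1/4 .
\end{equation}
The \emph{samples at $v$} are those of the edges incident to $v$. For a set $X$ of samples at $v$, let $k(X)$ be their total weight and let $S(X)$ be the set of colors that appear in them. The number of \emph{repetitions} in $X$ is $a^2k(X)-|S(X)|$.

\begin{definition}
A set $X$ of samples at $v$ is \emph{crowded} if $k(X)\le40d$ and $X$ has more than $a\cdot k(X)$ repetitions. A sample of an edge $e$ at $v$ is \emph{skewed at $v$} if the fraction of its entries that lie in $F_{v,e}$ exceeds $|F_{v,e}|/\ell+1/a$. A set of samples at $v$ is \emph{faulty} if it is crowded or consists of a single sample that is skewed at $v$.
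\end{definition}

\begin{lemma}\label{lem:samples}
The endpoints of each edge can deterministically agree on its samples, such that every node $v$ has a set of at most $6d$ samples that intersects every faulty set at $v$. This takes $O(\log^*(m+\ell))$ rounds with messages of $O(\log(m+\ell))$ bits.
\end{lemma}

\begin{proof}
Fix a node $v$, and draw all entries independently and uniformly from their lists. We show that the required set fails to exist with probability at most $8^{-d}$, and then apply Lemma~\ref{lem:lll}.

\myparagraph{Crowded sets.}
Let $X$ have weight $k\in[40d]$, and reveal its $a^2k$ entries one by one. Whatever the earlier entries are, the next one repeats one of them with probability at most $a^2k/\ell$. As $\ell\ge3500a^3d$ and $3500/\mathrm{e}>1280$, we get
\[
\Pr[X\text{ is crowded}]\ \le\ \binom{a^2k}{ak}\Big(\frac{a^2k}{\ell}\Big)^{ak}
\ \le\ \Big(\frac{\mathrm{e}\,a^3k}{\ell}\Big)^{ak}\ \le\ \Big(\frac{k}{1280d}\Big)^{k}.
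\]
Put $y:=k/(160d)\le1/4$. By~\eqref{eq:series}, the number of sets of weight $k$ is at most
\[
y^{-k}\prod_{e\ni v}\prod_i\big(1+y^{k(i)}\big)\ \le\ y^{-k}\exp(2dy)\ =\ \Big(\frac{160d}{k}\Big)^k\exp(k/80)\ \le\ \Big(\frac{320d}{k}\Big)^k .
\]
Since $|X|\le k(X)$, it follows that
\[
\sum_X2^{|X|}\Pr[X\text{ is crowded}]\ \le\ \sum_{k\ge1}\Big(\frac{2\cdot320}{1280}\Big)^k\ =\ 1 .
\]

\myparagraph{Skewed samples.}
By Hoeffding's inequality, a sample of weight $k$ is skewed at $v$ with probability at most $\exp(-2k)\le4^{-k}$. By~\eqref{eq:series}, these probabilities add up to at most $d/2$. Writing $p_X$ for the probability that $X$ is faulty, we conclude that
\[
\sum_X2^{|X|}p_X\ \le\ 1+d\ \le\ 2d .
\]

\myparagraph{Hitting all faulty sets.}
Take a maximal family of pairwise disjoint faulty sets, and let $Y$ be its union. Faulty sets are nonempty, so by maximality $Y$ intersects each of them. Whether $X$ is faulty depends only on the entries of $X$, so disjoint sets are faulty independently. Summing over all families $\mathcal F$ of pairwise disjoint nonempty sets of samples at $v$ gives
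\[
\mathbb E\big[2^{|Y|}\big]\ \le\ \sum_{\mathcal F}\prod_{X\in\mathcal F}2^{|X|}p_X\ \le\ \prod_X\big(1+2^{|X|}p_X\big)\ \le\ \exp(2d).
\]
By Markov's inequality, $\Pr[|Y|>6d]\le(\mathrm{e}^2/64)^d\le8^{-d}$.

\myparagraph{Runtime:}
Describe each entry by its position in the sorted list of its edge. The samples of an edge are then described by an element of a finite set $\Omega$ that is the same for all edges. Let $B_v\subseteq\Omega^{\deg(v)}$ be the set of outcomes in which no set of at most $6d$ samples intersects all faulty sets at $v$. Node $v$ knows $B_v$, and its density is at most $8^{-d}$.

The names of the colors do not matter for $B_v$. It is determined by $\deg(v)$, by which of the at most $d\ell$ list positions at $v$ hold equal colors, and by which of these positions $v$ forbids. So $B_v$ comes from a known family of at most $\Phi=(d+1)(2d\ell)^{d\ell}$ sets. As $d\le\ell$, Lemma~\ref{lem:lll} gives the stated bounds.
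\end{proof}

\subsubsection{From Samples to Colors}\label{sec:finish}

\begin{proof}[Proof of Lemma~\ref{lem:long}]
Compute the samples of Lemma~\ref{lem:samples}. Every node \emph{vetoes} a set of at most $6d$ samples that intersects all its faulty sets. The remaining four steps take $O(1)$ rounds.

\myparagraph{Step one, selecting a sample:}
The endpoints of each edge $e$ tell each other how many samples of $e$ they have vetoed. Let $b_e\le6d$ be the larger of the two numbers. An endpoint that attains it becomes the \emph{tail} of $e$, with ties broken by identifier, and the other becomes the \emph{head}.

Arrange the first $(b_e+1)^2$ samples of $e$ in a square. The tail names a row in which it has vetoed nothing, and the head names a column in which it has vetoed nothing. The edge selects the sample in this row and column, which neither endpoint has vetoed. As $(b_e+1)^2\le4^{b_e}$, its weight $k_e$ is at most $2b_e+1$. Let $O_v$ be the set of edges with tail $v$. Since $\sum_{e\in O_v}b_e\le6d$, we have
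\begin{equation}\label{eq:weights}
\sum_{e\in O_v}k_e\le13d\quad\text{for every node }v,\qquad\text{and so}\qquad k_e\le13d\quad\text{for every edge }e .
\end{equation}
From now on we identify each edge with its selected sample. No set of edges at a node is crowded, so every set $X$ of edges at a node satisfies
\begin{equation}\label{eq:expand}
|S(X)|\ \ge\ (a^2-a)\,k(X)\qquad\text{if }k(X)\le40d .
\end{equation}

\myparagraph{Step two, protecting edges:}
Every node $v$ builds a set $P_v$ of \emph{protected} edges, starting with $P_v=O_v$. While some edge $e\notin P_v$ at $v$ has $|S(e)\cap S(P_v)|>2ak_e$, it adds one such edge to $P_v$.

We claim that $k(P_v)\le26d$ throughout. Otherwise, consider the first moment at which $k(P_v)>26d$. By~\eqref{eq:weights}, we then have $k(P_v)\le39d$, and the added edges carry more than half of this weight. Adding an edge $e$ creates more than $2ak_e$ new repetitions. So $P_v$ has more than $a\cdot k(P_v)$ repetitions, contradicting~\eqref{eq:expand}.

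Thus~\eqref{eq:expand} applies to all subsets of $P_v$. By Hall's theorem, with $(a^2-a)k_e$ copies of each edge $e$, node $v$ can choose pairwise disjoint sets
\[
Q_{v,e}\subseteq S(e)\qquad\text{with}\qquad|Q_{v,e}|=(a^2-a)k_e\qquad(e\in P_v).
\]

\myparagraph{Step three, the offer of the tail:}
Let $e$ have tail $u$ and head $v$. Node $u$ sends $Q_{u,e}\setminus F_{u,e}$ to $v$, and $v$ deletes the colors of $F_{v,e}$ from this set. If $e\in P_v$, then $v$ also deletes all colors outside $Q_{v,e}$. If $e\notin P_v$, it instead deletes all colors of $S(P_v)$. Let $T_e$ be the set that remains.

The sample of $e$ is skewed at neither endpoint. So the number of colors in $S(e)$ that are forbidden by $u$ or $v$ is at most $(1-7/a+2/a)a^2k_e=(a^2-5a)k_e$. The last deletion removes at most $ak_e$ colors if $e\in P_v$, and at most $2ak_e$ colors otherwise. Therefore
\begin{equation}\label{eq:offer}
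|T_e|\ \ge\ (a^2-a)k_e-(a^2-5a)k_e-2ak_e\ =\ 2ak_e .
\end{equation}

\myparagraph{Step four, the choice of the head:}
Every node $v$ gives distinct colors to the edges with head $v$, taking the color of $e$ from $T_e$, and informs the tails. To see that this is possible, we check Hall's condition for a set $X$ of such edges. If $k(X)\le40d$, then~\eqref{eq:expand} and~\eqref{eq:offer} give
\[
\Big|\bigcup_{e\in X}T_e\Big|\ \ge\ |S(X)|-\sum_{e\in X}|S(e)\setminus T_e|\ \ge\ (a^2-a)k(X)-(a^2-2a)k(X)\ =\ a\cdot k(X)\ \ge\ |X| .
\]
If $k(X)>40d$, then by~\eqref{eq:weights} some subset of $X$ has weight between $27d$ and $40d$. The same calculation for this subset shows that the union has at least $27d\ge|X|$ colors.

\myparagraph{Correctness:}
Every edge receives a color from its list that neither endpoint forbids. Consider two edges $e$ and $f$ at a node $v$. If $v$ is the head of both, their colors differ by step four. Otherwise we may assume that $v$ is the tail of $e$. Then $e\in P_v$, and the color of $e$ lies in $Q_{v,e}\subseteq S(P_v)$.

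If $f\in P_v$, the color of $f$ lies in $Q_{v,f}$, whether $v$ is its tail or its head, and $Q_{v,f}$ is disjoint from $Q_{v,e}$. If $f\notin P_v$, then $v$ is the head of $f$, and the color of $f$ lies outside $S(P_v)$. In both cases the two colors differ.

\myparagraph{Message size:}
Step one sends numbers that are at most $6d+1$. The offer in step three takes one bit per entry of the selected sample, that is, $a^2k_e=O(a^2\log\ell)$ bits. Step four sends a position in a list.
\end{proof}

\section{\texorpdfstring{\boldmath Deterministic Distributed $(1+\eps)\Delta$-Edge-Coloring}{Deterministic Distributed (1+eps)Delta-Edge-Coloring}}\label{sec:few}

We prove Theorem~\ref{thm:few} by two reductions. The first splits $G$ into graphs of constant degree, and the second splits each of those into bipartite graphs. Each reduction finds a fractional splitting in $O(\log^* n)$ rounds and rounds it in $O(\log n)$ rounds. We work in the \LOCAL{} model, write $\|\cdot\|$ for the Euclidean norm, and use the following known results.

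\begin{enumerate}
\item[(A)] \emph{Balanced orientations}~\cite{GHK17,MNS26}. A graph of constant maximum degree can be oriented deterministically in $O(\log n)$ rounds so that the in-degree and out-degree of each node differ by at most $2$.
\item[(B)] \emph{Bipartite graphs}~\cite[Theorem 1.1]{BBN26}. For every constant $d$, a bipartite graph of maximum degree at most $d$ can be edge-colored with $d+1$ colors deterministically in $O(\log n)$ rounds.
\item[(C)] \emph{Vertex-coloring}~\cite{Lin92}. For every constant $d$, a graph of maximum degree at most $d$ can be vertex-colored with $d+1$ colors deterministically in $O(\log^* n)$ rounds.
\item[(D)] \emph{Expanders.} For every $\lambda>0$ there is a constant $D$ with the following property. For every $p\ge1$, there is a symmetric doubly stochastic $p\times p$ matrix $M$ with at most $D$ nonzero entries per row, such that $\|Mx\|\le\lambda\|x\|$ whenever the coordinates of $x$ sum to zero. One can take a power of the lazy random walk on a constant-degree expander with $p$ nodes; see, e.g.,~\cite[Section 2]{Din07}.
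\end{enumerate}

We begin with the rounding step. For an integer $h\ge2$, let $\err(h):=1+104\,h^{3/4}\lceil\log h\rceil$.

\begin{lemma}\label{lem:round}
Let $h\ge2$ be a constant integer and let $H$ have maximum degree at most $h$. Suppose that the endpoints of every edge $e$ know a probability distribution $\mu_e$ on a finite set of labels. Then, deterministically in $O(\log n)$ rounds, each edge $e$ can choose a label in the support of $\mu_e$, such that for every label $j$, every node $v$ has at most $\sum_{e\ni v}\mu_e(j)+\err(h)$ edges with label $j$.
\end{lemma}

\begin{proof}
We first solve a balancing problem. Given vectors $w_e$ with $\|w_e\|\le1$, we find signs $\sigma_e\in\{\pm1\}$ in $O(\log n)$ rounds such that
\begin{equation}\label{eq:balance}
\Big\|\sum_{e\ni v}\sigma_ew_e\Big\|\ \le\ 104\,h^{3/4}\qquad\text{for every node }v .
\end{equation}

\myparagraph{Balancing vectors.}
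Let $t:=\lceil h^{1/4}\rceil$. Compute a $(2h-1)$-edge-coloring by Theorem~\ref{thm:list}, and group its classes into at most $2t^2$ batches of at most $t^2$ classes each. Process the batches in order, and let $y_v$ be the sum of $\sigma_ew_e$ over the edges at $v$ in earlier batches.

Node $v$ sorts its edges of the current batch by the value $|\langle y_v,w_e\rangle|\in[0,\|y_v\|]$. It cuts the sorted sequence into at most $t$ consecutive groups of at most $t$ edges. Treat each group as a virtual node, and orient the batch by~(A). The tail $u$ of each edge $e$ then chooses $\sigma_e$ so that $\sigma_e\langle y_u,w_e\rangle\le0$.

In the sum $\sum_e\sigma_e\langle y_v,w_e\rangle$ over the batch edges at $v$, an outgoing edge contributes minus its value, and an incoming edge contributes at most its value. A group with smallest value $\alpha$ and largest value $\beta$ therefore contributes at most $2\alpha+t(\beta-\alpha)$. The differences $\beta-\alpha$ add up to at most $\|y_v\|$, so the whole sum is at most $3t\|y_v\|$.

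The batch adds a vector of norm at most $t^2$ to $y_v$. Hence it increases $\|y_v\|^2$ by at most $6t\|y_v\|+t^4$. If $\Gamma$ is the largest value that $\|y_v\|$ ever takes, then $\Gamma^2\le2t^2(6t\Gamma+t^4)$. This gives $\Gamma\le13t^3\le104h^{3/4}$ and proves~\eqref{eq:balance}.

\myparagraph{Choosing the labels.}
Let $k:=\lceil\log h\rceil$. Round each $\mu_e(j)$ up or down to a multiple of $2^{-k}$, keeping the total equal to $1$ and keeping zeros at zero. This raises each sum $\sum_{e\ni v}\mu_e(j)$ by at most $1$. Now $\mu_e$ is the uniform distribution on a multiset of $2^k$ labels.

Repeat the following $k$ times. Each edge splits its multiset into two halves, with distributions $\mu_e'$ and $\mu_e''$, and sets $w_e:=(\mu_e'-\mu_e'')/2$. Then $\|w_e\|\le1$, and the two halves have distributions $\mu_e\pm w_e$. Compute signs that satisfy~\eqref{eq:balance}, and replace $\mu_e$ by $\mu_e+\sigma_ew_e$. Each repetition changes every sum $\sum_{e\ni v}\mu_e(j)$ by at most $104h^{3/4}$. In the end each edge has a single label.
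\end{proof}

The next lemma replaces recursive degree splitting by a single step.

\begin{lemma}[Splitting to Constant Degree]\label{lem:split}
Let $0<\delta\le1/20$ be a constant, and let $h$ be a sufficiently large integer constant, depending on $\delta$. The edges of $G$ can be partitioned deterministically in $O(\log n)$ rounds into $p:=\lceil\Delta/h\rceil$ graphs of maximum degree at most $(1+5\delta)h$.
\end{lemma}

\begin{proof}
Compute a $3\Delta$-edge-coloring by Theorem~\ref{thm:main}, and group its classes into $p$ batches of at most $3h$ classes each. Let $x_v(i)$ be the number of edges at $v$ in batch $i$. Then $x_v(i)\le3h$ and $\sum_ix_v(i)\le hp$. Take $D$ and $M$ from~(D) with $\lambda^2=\delta^3/6$, and write $M(i,Z):=\sum_{j\in Z}M_{ij}$. We want to spread batch $i$ over the $p$ parts according to row $i$ of $M$, after letting each node veto a few parts.

\myparagraph{Subclaim:}
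Every node $v$ can choose sets $Z_v(i)\subseteq[p]$ with $M(i,Z_v(i))\le\delta$ for all $i\in[p]$, such that
\begin{equation}\label{eq:load}
\sum_{i\,:\,j\notin Z_v(i)}x_v(i)M_{ij}\ \le\ (1+\delta)h\qquad\text{for all }j\in[p].
\end{equation}

To prove this, let $x\ne0$ be obtained from $x_v$ by setting some coordinates to zero. Let $y:=Mx$ and $Z:=\{j:y_j>(1+\delta)h\}$. The average coordinate $\bar y$ of $y$ equals that of $x$, so $\bar y\le h$. For $j\in Z$ we thus have $y_j-\bar y>\delta h$, and hence
\[
y_j\ \le\ h+(y_j-\bar y)\ \le\ \frac{2(y_j-\bar y)}{\delta}\ \le\ \frac{2(y_j-\bar y)^2}{\delta^2h}.
\]
By~(D), $\sum_j(y_j-\bar y)^2\le\lambda^2\|x\|^2\le3h\lambda^2\sum_ix_i$. Therefore
\[
\sum_ix_i\,M(i,Z)\ =\ \sum_{j\in Z}y_j\ \le\ \frac{6\lambda^2}{\delta^2}\sum_ix_i\ =\ \delta\sum_ix_i .
\]
So some $i$ with $x_i>0$ has $M(i,Z)\le\delta$.

Starting from $x=x_v$, repeatedly pick such an $i$, set $Z_v(i):=Z$, and set $x_i$ to zero, until $x=0$. If $x_v(i)=0$, let $Z_v(i):=\emptyset$. Now fix $j$, and consider the first step at which $j\notin Z$. If there is none, the sum in~\eqref{eq:load} is zero. Otherwise, all batches that contribute to this sum are still present in $x$ at that step. So the sum is at most $y_j\le(1+\delta)h$, which proves the subclaim.

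\myparagraph{Algorithm:}
For an edge $e=\{u,v\}$ in batch $i$, let $\mu_e$ be row $i$ of $M$, conditioned on avoiding $Z_u(i)\cup Z_v(i)$. Apply Lemma~\ref{lem:round} to each batch separately, all in parallel. The label of an edge is its part.

We have $\mu_e(j)\le M_{ij}/(1-2\delta)$, and $\mu_e(j)=0$ if $j\in Z_v(i)$. Moreover, part $j$ receives edges from at most $D$ batches. By~\eqref{eq:load}, the degree of $v$ in part $j$ is at most
\[
\frac{1+\delta}{1-2\delta}\,h+D\cdot\err(3h)\ \le\ (1+4\delta)h+D\cdot\err(3h).
\]
As $D$ depends only on $\delta$, this is at most $(1+5\delta)h$ for sufficiently large $h$.
\end{proof}

\begin{lemma}[Coloring Graphs of Constant Degree]\label{lem:const}
Let $0<\delta\le1/20$ be a constant, and let $h$ be a sufficiently large integer constant, depending on $\delta$. A graph $H$ of maximum degree at most $h$ can be edge-colored with at most $(1+20\delta)h$ colors deterministically in $O(\log n)$ rounds.
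\end{lemma}

\begin{proof}
Let $r:=\lceil10\delta^{-6}\ln h\rceil$. By Hoeffding's inequality, two random vectors in $\{\pm1\}^r$ have an inner product of absolute value above $\delta^3r$ with probability at most $2h^{-5}$. So we can fix $h^2+1$ such vectors whose pairwise inner products have absolute value at most $\delta^3r$. By applying~(C) to the square of $H$, give each node $v$ one of them, $z_v$, so that distinct nodes within distance $2$ get different vectors.

Let $s_v$ be the sum of $z_u$ over the neighbors $u$ of $v$. For $h\ge\delta^{-3}$ we have
\[
\|s_v\|^2\ \le\ hr+h^2\delta^3r\ \le\ 2\delta^3h^2r .
\]
Call $j\in[r]$ \emph{balanced at $v$} if $|s_v(j)|\le\delta h$. All but at most $2\delta r$ coordinates are balanced at $v$.

For an edge $e=\{u,v\}$, let $J_e$ be the set of coordinates $j$ that are balanced at both endpoints and satisfy $z_u(j)\ne z_v(j)$. Then
\[
|J_e|\ \ge\ (1-\delta^3)r/2-4\delta r\ \ge\ (1-9\delta)r/2 .
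\]
For every $j$ and $v$, at most $(1+\delta)h/2$ edges $e$ at $v$ have $j\in J_e$. Indeed, there are none if $j$ is not balanced at $v$. If it is, at most $(h+\delta h)/2$ neighbors of $v$ have any given sign in coordinate $j$.

Apply Lemma~\ref{lem:round} with $\mu_e$ uniform on $J_e$. The edges with label $j$ form a bipartite graph, with sides given by coordinate $j$. Its maximum degree is at most $\frac{(1+\delta)h}{(1-9\delta)r}+\err(h)$. Color these $r$ graphs in parallel by~(B), with disjoint palettes. The number of colors is at most
\[
\frac{1+\delta}{1-9\delta}\,h+r\,(\err(h)+1)\ \le\ (1+19\delta)h+O\big(\delta^{-6}h^{3/4}\log^2h\big),
\]
which is at most $(1+20\delta)h$ for sufficiently large $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Assume that $\eps\le1$, and set $\delta:=\eps/60$. Choose $h$ large enough for Lemmas~\ref{lem:split} and~\ref{lem:const}, and let $\Delta_0:=h/\delta$. Split $G$ by Lemma~\ref{lem:split}. Color all parts in parallel, with disjoint palettes, by Lemma~\ref{lem:const} with degree bound $\lfloor(1+5\delta)h\rfloor$. This takes $O(\log n)$ rounds. For $\Delta\ge\Delta_0$, the number of colors is at most
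\[
\lceil\Delta/h\rceil\,(1+5\delta)(1+20\delta)h\ \le\ (1+\delta)(1+5\delta)(1+20\delta)\Delta\ \le\ \exp(26\delta)\,\Delta\ \le\ (1+\eps)\Delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:greedy}]
For the deterministic bound, use Theorem~\ref{thm:few} with $\eps=1/2$ if $\Delta\ge\Delta_0$, and Theorem~\ref{thm:list} otherwise. For the randomized bound, Elkin, Pettie, and Su~\cite{EPS15} compute a $(2\Delta-1)$-edge-coloring with high probability in $O(\log^* n)$ rounds when $\Delta\ge\log^2n$. For smaller $\Delta$, Theorem~\ref{thm:list} takes $O(\log\log n\cdot\log^* n)$ rounds.
\end{proof}

\begin{thebibliography}{BMNSU25}\small

\bibitem[ALM96]{ALM96} S.~Arora, F.~T. Leighton, and B.~M. Maggs. On-line algorithms for path selection in a nonblocking network. \emph{SIAM J. Comput.}, 1996.

\bibitem[BBKO22]{BBKO22} A.~Balliu, S.~Brandt, F.~Kuhn, and D.~Olivetti. Distributed edge coloring in time polylogarithmic in $\Delta$. In \emph{PODC}, 2022.

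\bibitem[BBN26]{BBN26} Y.~Bourreau, S.~Brandt, and A.~Narayanan. Fast distributed $(\Delta+1)$-edge coloring in bipartite graphs. arXiv:2610.22690, 2026.

\bibitem[BE11]{BE11} L.~Barenboim and M.~Elkin. Distributed deterministic edge coloring using bounded neighborhood independence. In \emph{PODC}, 2011.

\bibitem[Ber22]{Ber22} A.~Bernshteyn. A fast distributed algorithm for $(\Delta+1)$-edge-coloring. \emph{J. Combin. Theory Ser. B}, 2022.

\bibitem[BFH+16]{BFH16} S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela, and J.~Uitto. A lower bound for the distributed Lov\'asz local lemma. In \emph{STOC}, 2016.

\bibitem[BKO20]{BKO20} A.~Balliu, F.~Kuhn, and D.~Olivetti. Distributed edge coloring in time quasi-polylogarithmic in Delta. In \emph{PODC}, 2020.

\bibitem[BMNSU25]{BMNSU25} S.~Brandt, Y.~Maus, A.~Narayanan, F.~Schager, and J.~Uitto. On the locality of Hall's theorem. In \emph{SODA}, 2025.

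\bibitem[BMU19]{BMU19} S.~Brandt, Y.~Maus, and J.~Uitto. A sharp threshold phenomenon for the distributed complexity of the Lov\'asz local lemma. In \emph{PODC}, 2019.

\bibitem[BMV26]{BMV26} J.~Blikstad, Y.~Maus, and T.~de~Vos. Deterministic edge coloring with few colors in CONGEST. arXiv:2603.02689, 2026.

\bibitem[CD26]{CD26} Y.-J. Chang and N.~Dolatabadi. Introvert clustering for distributed graph algorithms. arXiv:2609.10044, 2026.

\bibitem[CHL+18]{CHLPU18} Y.-J. Chang, Q.~He, W.~Li, S.~Pettie, and J.~Uitto. The complexity of distributed edge coloring with small palettes. In \emph{SODA}, 2018.

\bibitem[CKP19]{CKP19} Y.-J. Chang, T.~Kopelowitz, and S.~Pettie. An exponential separation between randomized and deterministic complexity in the LOCAL model. \emph{SIAM J. Comput.}, 2019.

\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 2007.

\bibitem[EPS15]{EPS15} M.~Elkin, S.~Pettie, and H.-H. Su. $(2\Delta-1)$-edge-coloring is much easier than maximal matching in the distributed setting. In \emph{SODA}, 2015.

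\bibitem[ET90]{ET90} P.~Erd\H{o}s and P.~Tetali. Representations of integers as the sum of $k$ terms. \emph{Random Structures \& Algorithms}, 1990.

\bibitem[FGK17]{FGK17} M.~Fischer, M.~Ghaffari, and F.~Kuhn. Deterministic distributed edge-coloring via hypergraph maximal matching. In \emph{FOCS}, 2017.

\bibitem[FHK16]{FHK16} P.~Fraigniaud, M.~Heinrich, and A.~Kosowski. Local conflict coloring. In \emph{FOCS}, 2016.

\bibitem[GG24]{GG24} M.~Ghaffari and C.~Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. In \emph{FOCS}, 2024.

\bibitem[GHK+17]{GHK17} M.~Ghaffari, J.~Hirvonen, F.~Kuhn, Y.~Maus, J.~Suomela, and J.~Uitto. Improved distributed degree splitting and edge coloring. In \emph{DISC}, 2017.

\bibitem[GK21]{GK21} M.~Ghaffari and F.~Kuhn. Deterministic distributed vertex coloring: Simpler, faster, and without network decomposition. In \emph{FOCS}, 2021.

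\bibitem[GKMU18]{GKMU18} M.~Ghaffari, F.~Kuhn, Y.~Maus, and J.~Uitto. Deterministic distributed edge-coloring with fewer colors. In \emph{STOC}, 2018. arXiv:1711.05469.

\bibitem[KS87]{KS87} H.~J. Karloff and D.~B. Shmoys. Efficient parallel algorithms for edge coloring problems. \emph{J. Algorithms}, 1987.

\bibitem[Kuh09]{Kuh09} F.~Kuhn. Weak graph colorings: Distributed algorithms and applications. In \emph{SPAA}, 2009.

\bibitem[Kuh20]{Kuh20} F.~Kuhn. Faster deterministic distributed coloring through recursive list coloring. In \emph{SODA}, 2020.

\bibitem[Lin92]{Lin92} N.~Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 1992.

\bibitem[MNS26]{MNS26} Y.~Maus, A.~Nolin, and F.~Schager. Fast deterministic distributed degree splitting. arXiv:2604.00724, 2026.

\bibitem[MT20]{MT20} Y.~Maus and T.~Tonoyan. Local conflict coloring revisited: Linial for lists. In \emph{DISC}, 2020.

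\bibitem[PR01]{PR01} A.~Panconesi and R.~Rizzi. Some simple distributed algorithms for sparse networks. \emph{Distributed Computing}, 2001.

\bibitem[SV05]{SV05} S.~Sanghvi and S.~Vadhan. The round complexity of two-party random selection. In \emph{STOC}, 2005.

\bibitem[UW87]{UW87} E.~Upfal and A.~Wigderson. How to share memory in a distributed system. \emph{J. ACM}, 1987.

\end{thebibliography}

\end{document}
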